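\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pick}{Pick}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\title{Pick interpolation on the polydisk is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Abstract: For free holomorphic functions, and for ordinary holomorphic functions on the disk and the bidisk, the Pick interpolation problem is settled by finitely many matrix inequalities. We prove that on the polydisk in three or more variables no finite system of polynomial inequalities settles it. In eight or more variables no algorithm does, even when the number of nodes is fixed.

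\section{Introduction}

\subsection{Pick problems and realization formulas}\label{ssintro}

The Schur class $\cS_d$ consists of the holomorphic functions of modulus at most $1$ on the polydisk $\D^d$. An $N$-point Pick problem is a list of nodes $\lambda_1,\dots,\lambda_N\in\D^d$ and values $w_1,\dots,w_N\in\C$. It is solvable if some $F\in\cS_d$ satisfies $F(\lambda_i)=w_i$ for every $i$. When $d=1$, for example, Pick \cite{pick} proved that this happens exactly when
\[
\left[\frac{1-\bar w_jw_i}{1-\bar\lambda_j\lambda_i}\right]_{i,j=1}^N\ \ge\ 0 .
\]
It is a long-standing problem to find the corresponding theorem for general $d$; see \cite{ambook} for background.

\begin{defin}\label{defpick}
We let $\Pick(d,N)\subseteq(\D^d)^N\times\C^N$ denote the set of solvable $N$-point Pick problems. Nodes may be repeated.
\end{defin}

On the bidisk the answer is due to Agler \cite{ag88}; see also \cite{bt98,am99}. A problem is solvable if and only if there are positive semi-definite matrices $\Gamma^r$ such that
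\begin{equation}\label{agler}
1-\bar w_jw_i=\sum_{r=1}^d\bigl(1-\overline{\lambda_j^r}\,\lambda_i^r\bigr)\Gamma^r_{ij}.
\end{equation}
Hence $\Pick(2,N)$ is semialgebraic, that is, a finite Boolean combination of sets defined by polynomial inequalities. This consequence goes back to Cole and Wermer \cite{cw94}.

In non-commuting variables, the dimension causes no difficulty. Let $\delta$ be a matrix of free polynomials, and let $G_\delta$ be the set of $d$-tuples $x$ of square matrices with $\|\delta(x)\|<1$. Agler and McCarthy \cite{am15a} proved that every free holomorphic function $\phi$ bounded by $1$ on $G_\delta$ has a model
\[
1-\phi(y)^*\phi(x)=u(y)^*[1-\delta(y)^*\delta(x)]u(x)
\]
and a realization. From this they derived a Pick theorem on $G_\delta$ \cite{am15b}. For scalar nodes in the free polydisk their criterion is \eqref{agler}, whatever $d$ is.

What remains is the commutative problem for $d\ge3$. Kosi\'nski \cite{kos} solved it for three nodes. Cole, Lewis and Wermer \cite{clw} gave a criterion for any number of nodes, which quantifies over an infinite dimensional family of measures. Varopoulos's counterexample to von Neumann's inequality \cite{var} shows that \eqref{agler} is no longer necessary. Hartz \cite{hartz} bounded the size of this failure, and the recent preprint \cite{pre} asserts that it is unbounded. These last results concern the particular criterion \eqref{agler}. They leave open the possibility that some other realization formula, or some other finite condition, describes $\Pick(d,N)$. Our first theorem shows that no semialgebraic condition does.

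\medskip
{\bf Theorem \ref{thmtri}.} If $d\ge3$ and $N\ge30$, then $\Pick(d,N)$ is not semialgebraic.
\medskip

This excludes every criterion built from polynomial inequalities in the data and finitely many auxiliary matrices of bounded size, however they are quantified. One could still hope for a criterion involving transcendental functions, or at least for a decision procedure. Our main theorem says that in eight variables the Pick problem contains the halting problem.

\medskip
{\bf Theorem \ref{thmmain}.} There is an integer $N$ such that the following hold for every $d\ge8$.

(1) No algorithm decides whether an $N$-point Pick problem on $\D^d$, whose nodes and values are algebraic, is solvable. The unsolvable problems form a complete recursively enumerable set.

(2) The set $\Pick(d,N)$ is not definable in any o-minimal expansion of the real field.
\medskip

By (2), adding the exponential function and restricted real analytic functions to the language does not produce a criterion. The theorem also has a consequence for the solutions themselves. On the disk and the bidisk, every solvable problem has a rational solution \cite{ambook}.

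\medskip
{\bf Corollary \ref{corrat}.} There is a solvable Pick problem on $\D^8$, with algebraic data, that has no rational solution.
\medskip

Theorem \ref{thmmain} concerns exact solvability, and does not preclude numerical approximation of the least norm of an interpolant. We do not know whether it holds for $3\le d\le7$.

\subsection{The structure of extremal solutions}

Finitely many interpolation conditions can force a Schur function to be unimodular on a hypersurface of the torus, while leaving it infinitely many degrees of freedom. In the examples we construct, this freedom is a holomorphic function $c$, and the bound $|F|\le1$ becomes a pair of \emph{linear} inequalities
\[
\sigma_-\ \le\ \re c\ \le\ \sigma_+ .
\]
Here $c$ is a polynomial in two real variables whose coefficients are functions on the bidisk. The obstacles $\sigma_\pm$ are arbitrary small polynomials, recorded in the positions of the nodes. Their degree may be much larger than that of $c$. The precise statement is Theorem \ref{thmobs}.

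Where the two obstacles touch, they impose equations. A pluriharmonic function on $\T^2$ that vanishes on the product of an arc and a circle depends on only one variable. Two such functions, one of each variable, can then be equated along a curve. In this way we obtain linear equations among the dilates and translates $V(a\theta+\gamma)$ of unknown functions on the circle. On Fourier coefficients these equations can simulate a computer.

The last step uses known ideas: Conway's arithmetic encoding of register machines \cite{conway}, and the passage from such iterations to functional equations, which Berg and Meinardus \cite{bm} used for the Collatz problem. The new part is the construction of the Pick problems.

\section{Structure of the Paper}

Section \ref{secbasic} collects facts about semialgebraic sets and proves two lemmas from function theory. Section \ref{sectri} treats the tridisk, and is not used afterwards.

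The next three sections reduce linear problems to Pick problems. Section \ref{secflat} constructs a family of polynomials in one variable for which a bound on the modulus confines the real part of a coefficient to an interval. Section \ref{secobs} uses this family to encode obstacle problems. Section \ref{seclin} shows that obstacle problems can express systems of linear conditions.

In Section \ref{secmach} we build a system that simulates a register machine. The main theorem follows in Section \ref{secmain}. Section \ref{secindex} is an index.

\section{Basic Notions}\label{secbasic}

Throughout, $J=[-1,1]$, and $\zeta=(\zeta_1,\zeta_2)=(e^{i\theta_1},e^{i\theta_2})$ denotes a point of $\T^2$. We write $A(\D^2)$ for the bidisk algebra. For boundary values of bounded holomorphic functions on the polydisk we refer to \cite{rudin}.

\subsection{Semialgebraic sets and algorithms}

We use the Tarski--Seidenberg theorem in the following forms \cite{bpr}. A set defined from polynomial inequalities by Boolean operations and real quantifiers is semialgebraic. If the coefficients are algebraic numbers, the elimination of quantifiers is effective, and a sentence is true over $\R$ exactly when it is true over the real algebraic numbers. An algebraic number is given to an algorithm by its minimal polynomial and an isolating rectangle.

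An expansion of the real field is \emph{o-minimal} if each definable subset of $\R$ is a finite union of points and intervals \cite{vdd}.

\begin{defin}\label{deffam}
An \emph{algebraic family} of $N$-point Pick problems assigns a problem $(\lambda,w)$, specified up to the order of the pairs $(\lambda_i,w_i)$, to each point $x$ of a subset of $\R^k$. We require that the set of triples $(x,\lambda,w)$ be semialgebraic and defined over the real algebraic numbers.
\end{defin}

In an algebraic family, if $x$ has algebraic coordinates then so does $(\lambda,w)$, and $(\lambda,w)$ can be computed from $x$.

\begin{prop}\label{propre}
The unsolvable Pick problems with algebraic data form a recursively enumerable set.
\end{prop}
\begin{proof}
Let $r<1$ be a rational bound for the moduli of the coordinates of the nodes. If $F\in\cS_d$, its $k$th Fej\'er mean $F_k$ is a polynomial in $\cS_d$ of degree less than $k$ in each variable. The coefficients of $z^\alpha$ in $F$ and $F_k$ differ by at most $|\alpha|/k$. So if $F$ is a solution, then
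\[
|F_k(\lambda_i)-w_i|\le \frac{d}{k(1-r)^{d+1}},\qquad 1\le i\le N .
\]
Conversely, if polynomials with these properties exist for every $k$, Montel's theorem gives a solution. For each $k$ their existence is decidable. Thus a problem is unsolvable exactly when one of a sequence of decidable tests fails.
\end{proof}

\subsection{Monomials}

Monomials are determined within $\cS_d$ by finitely many values. Scheinker \cite{sch} proved such a result for rational inner functions; we need an explicit set of nodes.

\begin{lem}\label{lemgrid}
Let $a_j=1/(j+2)$. If $\Phi\in\cS_d$ agrees with $z^\alpha$ on the grid $\prod_{r=1}^d\{a_0,\dots,a_{\alpha_r}\}$, then $\Phi=z^\alpha$.
\end{lem}
\begin{proof}
Put $k_n(z)=\prod_{j=0}^n|z-a_j|^{-2}$ on $\T$. For $f$ holomorphic near $\overline\D$,
\[
\int_\T \bar z^nf\,k_n\,\frac{|dz|}{2\pi}
=\frac1{2\pi i}\int_\T\frac{f(z)\,dz}{\prod_{j=0}^n(z-a_j)(1-a_jz)},
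\]
and this is a fixed linear combination of $f(a_0),\dots,f(a_n)$. Apply this in each variable to the dilates of $\Phi$ and pass to the limit. We find that the integral of $\bar z^\alpha\Phi\prod_r k_{\alpha_r}(z_r)$ over $\T^d$ depends only on the values of $\Phi$ on the grid. It therefore equals the integral of $\prod_r k_{\alpha_r}(z_r)$. As $|\Phi|\le1$, we have $\bar z^\alpha\Phi=1$ almost everywhere.
\end{proof}

\subsection{Nearly pluriharmonic functions}

\begin{defin}\label{defnp}
A real function $u\in L^\infty(\T^2)$ is \emph{nearly pluriharmonic} if $\hat u(j,k)=0$ for all but finitely many $(j,k)$ with $jk<0$.
\end{defin}

\begin{lem}\label{lemarc}
If $u$ is nearly pluriharmonic and vanishes a.e.\ on $E\times\T$ for some arc $E$, then $u$ is a.e.\ a function of $\zeta_1$ alone. The same holds with the variables interchanged.
\end{lem}
\begin{proof}
For $k>0$, the $k$th Fourier coefficient of $u$ in the second variable is a bounded function of $\zeta_1$ whose spectrum is bounded below. After multiplication by a power of $\zeta_1$ it lies in $H^\infty$. It vanishes on $E$, so it is zero. As $u$ is real, the coefficients with $k<0$ vanish too.
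\end{proof}

\section{The Tridisk}\label{sectri}

In this section $y=\frac12(z_2/z_3+z_3/z_2)$. The symmetric homogeneous polynomials of degree $4$ in $(z_2,z_3)$ are the functions $z_2^2z_3^2P(y)$ with $\deg P\le2$. The supremum of such a function on the bidisk is the supremum of $|P|$ on $J$.

\begin{lem}\label{lemlens}
Let $0<a<1$ and $r\ge0$. There is an $F\in\cS_3$ in whose Taylor series the terms with $\alpha_1\le1$ and $\alpha_2+\alpha_3=4$ sum to
\begin{equation}\label{lensdata}
z_2^2z_3^2\,\bigl[\,1+iay-(1+rz_1)y^2\,\bigr]
\end{equation}
if and only if $r\le\frac2\pi\sqrt{1-a^2}\,\arccos a$.
\end{lem}
\begin{proof}
For $c\in\C$ and real $y$,
\[
|1+iay-cy^2|^2=1+y^2\bigl(a^2-2\re c-2ay\operatorname{Im}c+|c|^2y^2\bigr).
\]
The expression in parentheses is convex in $y$. So $|1+iay-cy^2|\le1$ on $J$ exactly when this holds at $y=\pm1$, that is, when $c$ lies in the lens
\[
\Omega=\{c:\ |c-1-ia|\le1,\ |c-1+ia|\le1\}.
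\]
With $\vartheta=\arccos a$, the lens has vertices $1\pm\sin\vartheta$ and interior angles $2\vartheta$. Hence
\[
\psi(z)=1+\sin\vartheta\,\tanh\Bigl(\frac{2\vartheta}\pi\artanh z\Bigr)
\]
maps $\D$ conformally onto its interior, and $\psi'(0)$ is the bound in the lemma. If $r\le\psi'(0)$, take $F=z_2^2z_3^2[1+iay-\psi(rz_1/\psi'(0))\,y^2]$.

Conversely, suppose $F$ exists. By averaging, we may assume that $F$ is homogeneous of degree $4$ and symmetric in $(z_2,z_3)$. So
\[
F=z_2^2z_3^2\,[\,c_0(z_1)+c_1(z_1)y-c(z_1)y^2\,].
\]
Taking $y=0$ gives $|c_0|\le1=c_0(0)$, so $c_0\equiv1$. For each $z_1$ the modulus of the bracket on $J$ is then greatest at $y=0$, so $\re c_1\equiv0$. Thus $c_1\equiv ia$, and $c$ maps $\D$ into $\Omega$ with $c(0)=1$. The Schwarz lemma gives $r=c'(0)\le\psi'(0)$.
\end{proof}

\begin{thm}\label{thmtri}
If $d\ge3$ and $N\ge30$, then $\Pick(d,N)$ is not semialgebraic.
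\end{thm}
\begin{proof}
By repeating a node and setting coordinates equal to zero, it suffices to treat $\Pick(3,30)$. Suppose this set is semialgebraic. Let $I$ be the set of the $30$ multi-indices with $\alpha_1\le1$ and $\alpha_2+\alpha_3\le4$. For $0<\eps<1/4$, take the nodes $\eps\alpha$, $\alpha\in I$.

If $w=(w_\alpha)_{\alpha\in I}$, let $\Delta^\alpha w$ be the iterated forward difference of $w$ at $0$. It involves only indices in $I$. As $w$ ranges over the solvable data and $\eps$ varies, the points
\[
\Bigl(\eps,\ \Bigl(\frac{\Delta^\alpha w}{\alpha!\,\eps^{|\alpha|}}\Bigr)_{\alpha\in I}\Bigr)
\]
form a semialgebraic set. By Cauchy's estimates, these divided differences converge to Taylor coefficients as $\eps\to0$, uniformly over $\cS_3$. Since $\cS_3$ is compact, the slice at $\eps=0$ of the closure of this set is $\{(\hat F(\alpha))_{\alpha\in I}:F\in\cS_3\}$. This slice is therefore semialgebraic.

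By Lemma \ref{lemlens}, $\arccos$ is then a semialgebraic function on $(0,1)$. So a non-trivial polynomial relation between $\vartheta$ and $\cos\vartheta$ holds on an interval, and hence on $\R$. This is impossible, as the cosine is periodic and not constant.
\end{proof}

\section{A Polynomial with Two Flat Peaks}\label{secflat}

We use a theorem of Davis \cite{davis}. If the successive differences of the real numbers $v_1,\dots,v_k$ are non-zero and alternate in sign, then there is a real polynomial of degree $k+1$ with simple real critical points $y_1<\dots<y_k$ at which it takes the values $v_1,\dots,v_k$.

Let $W$ be such a polynomial, of degree $11$, for the values
\[
2,\ 0,\ 2,\ 0,\ 1,\ 0,\ 1,\ 0,\ 1,\ 0 .
\]
After an affine change of variable, $y_1=-1$ and $y_{10}=1$. By Tarski--Seidenberg we can choose $W$ with algebraic coefficients. Put
\[
b=y_3,\qquad g_0=(y-y_2)(y-y_4)(y-y_6)(y-y_8),\qquad Y=(1+y)(y-b)^2 .
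\]
Since $W$ is monotone between consecutive critical points,
\begin{equation}\label{wfactor}
W=(1-y)^2g_0^2E_1,\qquad 2-W=(1+y)\,Y\,H_1,
\end{equation}
where $E_1$ and $H_1$ are polynomials that are strictly positive on $J$, and $\deg E_1=1$. Let $E_0=(1-y)E_1$.

We now perturb these factors. For parameters $\alpha,\beta$, let
\begin{align*}
g&=g_0+\alpha(1+y)(y-b)+\beta Y,\qquad\qquad G=(1-y)g^2,\\
E&=E_0-2\alpha\,\frac{E_0(b)}{g_0(b)}\,(1+y)(y-b).
\end{align*}
The values of $GE$ at $-1$ and $b$, and its derivative at $b$, do not depend on $(\alpha,\beta)$. At $(\alpha,\beta)=0$ we have $GE=W$. So there is a polynomial $H$ in $(y,\alpha,\beta)$ with
\[
GE+YH=2 .
\]
Define
\begin{equation}\label{sigmas}
\sigma_-=-\frac{E(1)}{Y(1)},\qquad \sigma_+=\frac{H(-1)}{G(-1)} .
\end{equation}

Then $\sigma_-$ is a non-zero multiple of $\alpha$. As for $\sigma_+$, the number $G(-1)$ is a positive constant, and $H(-1)=-(GE)'(-1)/(1+b)^2$. All the perturbations vanish at $-1$ and $W'(-1)=0$, so $(GE)'(-1)$ is a linear form in $(\alpha,\beta)$. The coefficient of $\beta$ in it is $4g_0(-1)E_0(-1)(1+b)^2\ne0$. Hence \eqref{sigmas} is an invertible linear change of parameters. From now on we regard $\sigma_-$ and $\sigma_+$ as the parameters.

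For $c\in\C$, define
\begin{equation}\label{pc}
P_c\ =\ 1-G\,(E+cY)\ =\ -1+Y\,(H-cG).
\end{equation}
Then $P_c=cy^{12}+\text{lower terms}$. Each coefficient is affine in $c$ and has degree at most $3$ in $(\sigma_-,\sigma_+)$.

Substitute $y=\frac12(\omega+\omega^{-1})$, and let
\begin{equation}\label{qpm}
q_+(\omega)=(\omega-1)(2\omega)^4g(y),\qquad q_-(\omega)=(\omega+1)(\omega^2-2b\omega+1).
\end{equation}
These are monic polynomials of degrees $9$ and $3$, with coefficients affine in $\sigma_\pm$. For all complex $\sigma_\pm$, their roots are non-zero and the set of roots of each is closed under $\omega\mapsto1/\omega$. The functions $G$ and $Y$ are constant multiples of $\omega^{-9}q_+^2$ and $\omega^{-3}q_-^2$. In particular, $P_c=\pm1$ at the roots of $q_\pm$.

\begin{lem}\label{lemflat}
There is a rational $\eps_0>0$ such that the following hold whenever $\sigma_-,\sigma_+\in[-\eps_0,\eps_0]$.

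(1) The polynomial $q_+q_-$ has $12$ distinct roots, all on $\T$.

(2) If $|c|\le\eps_0$ and $\sigma_-\le\re c\le\sigma_+$, then $|P_c|\le1$ on $J$.

(3) Let $P=\sum_{j=-12}^{12}p_j\omega^j$ satisfy $|P|\le1$ on $\T$, and $P=\pm1$ at the roots of $q_\pm$. Then $R=2^{11}(p_{12}+\overline{p_{-12}})$ is real, and $\sigma_-\le R\le\sigma_+$.
\end{lem}
\begin{proof}
(1) For small real parameters, $g$ has four simple roots in $(-1,1)\setminus\{b\}$.

(2) Write $c=R+iI$. On $J$, \eqref{pc} gives
\[
1-|P_c|^2=GY\,\bigl[(E+RY)(H-RG)-I^2GY\bigr],
\]
and $0\le GY\le C(1-y^2)$. Write
\[
E+RY=(E+RY)(1)+(1-y)\tilde E,\qquad H-RG=(H-RG)(-1)+(1+y)\tilde H .
\]
By \eqref{sigmas} and the hypothesis, the two constant terms are non-negative. The polynomials $\tilde E$ and $\tilde H$ depend continuously on $(\sigma_-,\sigma_+,R)$. By \eqref{wfactor}, they equal $E_1$ and $H_1$ when these parameters vanish. So for small $\eps_0$ the product $(E+RY)(H-RG)$ is at least a fixed positive multiple of $1-y^2$. After decreasing $\eps_0$, it dominates $I^2GY$.

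(3) The function $\re P$ has an extremum on $\T$ at each root of $q_+q_-$. So $\re P-P_0$ is a real trigonometric polynomial of degree at most $12$ that vanishes to second order at these $12$ points. It is therefore a real multiple of $GY$. This means that $\re P=P_R$ for some real $R$, and the coefficient of $\omega^{12}$ identifies $R$. Since $-1\le P_R\le1$ on $J$, \eqref{pc} shows that $E+RY\ge0$ and $H-RG\ge0$ on $J$. Evaluate the first inequality at $1$ and the second at $-1$.
\end{proof}

\section{Obstacle Problems}\label{secobs}

\begin{defin}\label{defobs}
An \emph{obstacle of degree $D$} is a polynomial in $\zeta_1^{\pm1},\zeta_2^{\pm1},s,t$, with all exponents at most $D$ in absolute value, that maps $\T^2\times J^2$ into $[-\eps_0,\eps_0]$.
\end{defin}

\begin{thm}\label{thmobs}
Let $D,e_1,e_2$ be positive integers. There are an integer $N$ and an algebraic family of $N$-point Pick problems on $\D^8$, indexed by the pairs $(\sigma_-,\sigma_+)$ of obstacles of degree $D$, with the following properties.

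(1) Suppose $c$ is a polynomial in $(s,t)$ of bidegree at most $(e_1,e_2)$, with coefficients in $A(\D^2)$, and that $|c|\le\eps_0$ and $\sigma_-\le\re c\le\sigma_+$ on $\T^2\times J^2$. Then the problem is solvable.

(2) Suppose the problem is solvable. Then there is a polynomial $R$ in $(s,t)$ of bidegree at most $(e_1,e_2)$, with nearly pluriharmonic coefficients, such that $\sigma_-\le R\le\sigma_+$ on $\{\zeta\}\times J^2$ for almost every $\zeta$.
\end{thm}

The proof takes up the rest of this section.

\subsection{Step 1}

In this step we define the Pick problem. Let $M=3D$, and introduce the following functions of $z=(z_1,\dots,z_8)$:
\[
\mu=\frac{z_3}{z_4},\qquad \nu=\frac{z_5}{z_6},\qquad \omega=\frac{z_7}{z_8}\,(z_1z_2\mu\nu)^M,
\]
\begin{equation}\label{defB}
B=(z_1z_2)^{12M}(z_3z_4)^{12M+e_1}(z_5z_6)^{12M+e_2}(z_7z_8)^{12}.
\end{equation}
The Laurent monomial $B\,z_1^{a_1}z_2^{a_2}\mu^k\nu^l\omega^j$ has non-negative exponents in $z$ if and only if
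\begin{equation}\label{expo}
|j|\le12,\quad a_1,a_2\ge-(12+j)M,\quad |k+jM|\le12M+e_1,\quad |l+jM|\le12M+e_2 .
\end{equation}

In the obstacles, substitute
\begin{equation}\label{subst}
\zeta=(z_1,z_2),\qquad s=\tfrac12(\mu+\mu^{-1}),\qquad t=\tfrac12(\nu+\nu^{-1}).
\end{equation}
The coefficients of $q_\pm$ become Laurent polynomials in $z_1,\dots,z_6$ with exponents at least $-D$. Let $\rho_1,\dots,\rho_9$ be the roots of $q_+$ and $\rho_{10},\rho_{11},\rho_{12}$ those of $q_-$, counted with multiplicity. Put $\epsilon_k=1$ for $k\le9$ and $\epsilon_k=-1$ otherwise.

Let $\xi=(z_1\cdots z_6)^D$. The numbers $\xi\rho_k$ are the roots of a monic polynomial whose coefficients are polynomials in $z_1,\dots,z_6$. So each power sum $\sum_k(\xi\rho_k)^n$ is a polynomial. By Lemma \ref{lemflat}(1) it is bounded by $12$ on $\T^6$, and hence on $\D^6$. Since $n$ is arbitrary, $|\xi\rho_k|\le1$. As $1/\rho_k$ is also a root, we have, with $\D_*=\D\setminus\{0\}$,
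\begin{equation}\label{rootbd}
|\xi\rho_k|\le1,\qquad|\xi/\rho_k|\le1\qquad\text{on }\D_*^6 .
\end{equation}

For $x=(z_1,\dots,z_6,v)\in\D_*^7$, define
\begin{equation}\label{nodes}
\lambda_k(x)=\bigl(z_1,\dots,z_6,\ v\,\xi\rho_k\,(z_4z_6)^M,\ v\,\xi\,(z_1z_2z_3z_5)^M\bigr).
\end{equation}
This point lies in $\D^8$, and $\omega=\rho_k$ there. Moreover,
\[
\Theta(x)=B(\lambda_k(x))\,(\xi/\rho_k)^{12}
\]
is a monomial in $x$ that depends neither on $k$ nor on the obstacles. Let $\Lambda\subset\D_*^7$ be the grid that Lemma \ref{lemgrid} associates with $\Theta$. Our Pick problem is
\begin{equation}\label{problem}
F(\lambda_k(x))=\epsilon_kB(\lambda_k(x)),\qquad x\in\Lambda,\quad 1\le k\le12 .
\end{equation}
This is an algebraic family, with $N=12|\Lambda|$.

\subsection{Step 2}

We prove (1). Make the substitution \eqref{subst} in $c$ as well, and let $F=BP_c$. The coefficients of $\omega^{\pm12}$ in $P_c$ equal $2^{-12}c$, so their monomials have
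\[
a_1,a_2\ge0,\qquad |k|\le e_1,\qquad |l|\le e_2 .
\]
For $|j|\le11$, the monomials in the coefficient of $\omega^j$ have
\[
a_1,a_2\ge-3D,\qquad |k|\le3D+e_1,\qquad |l|\le3D+e_2 .
\]
In both cases \eqref{expo} holds. So $F$ is holomorphic on $\D^8$ and continuous on its closure. Lemma \ref{lemflat}(2) gives $|F|\le1$ on $\T^8$, whence $F\in\cS_8$. Finally, $F$ satisfies \eqref{problem} because $P_c=\pm1$ at the roots of $q_\pm$.

\subsection{Step 3}

Let $F\in\cS_8$ satisfy \eqref{problem}. In this step we show that the equations \eqref{problem} hold for every $x\in\D_*^7$. Put
\[
f_k(x)=\epsilon_kF(\lambda_k(x))\,(\xi/\rho_k)^{12}.
\]
By \eqref{rootbd}, $|f_k|\le1$. For each $n\ge1$, the function $\sum_k(f_k-\Theta)^n$ is a sum of values of holomorphic functions over the roots of $q_+$ and over the roots of $q_-$. By the residue theorem it is holomorphic on $\D_*^7$. Being bounded, it extends holomorphically to $\D^7$.

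In particular $\Phi=\frac1{12}\sum_kf_k$ belongs to $\cS_7$. It agrees with $\Theta$ on $\Lambda$, so $\Phi=\Theta$ by Lemma \ref{lemgrid}. Consequently
\[
\frac1{12}\sum_k|f_k-\Theta|^2=\frac1{12}\sum_k|f_k|^2-|\Theta|^2\le1-|\Theta|^2 .
\]
The right-hand side tends to $0$ uniformly on $r\T^7$ as $r\to1$. By the maximum principle, all the power sums $\sum_k(f_k-\Theta)^n$ vanish identically. So $f_k=\Theta$ for every $k$, as required.

\subsection{Step 4}

We prove (2). Let $\T^3$ act on $\D^8$ by multiplying each of the pairs $(z_3,z_4)$, $(z_5,z_6)$, $(z_7,z_8)$ by a unimodular scalar. For each sign, the set of points $\lambda_k(x)$ with $\epsilon_k$ of that sign is invariant. Indeed, rotating $(z_3,z_4)$ or $(z_5,z_6)$ in $x$ does not change the roots. It multiplies the last two entries of \eqref{nodes} by a common unimodular factor, which can be adjusted at will by rotating $v$.

By Step 3, we may therefore replace $F$ by its homogeneous component that has the same degree as $B$ in each of the three pairs. This component is obtained by averaging over $\T^3$. It lies in $\cS_8$, and still equals $\epsilon_kB$ at every $\lambda_k(x)$. Write
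\[
P=F/B=\sum_{j=-12}^{12}p_j(z_1,z_2,\mu,\nu)\,\omega^j .
\]
Each $p_j$ is a Laurent polynomial in $(\mu,\nu)$ with coefficients in $(z_1z_2)^{-24M}H^\infty(\D^2)$, and its monomials satisfy \eqref{expo}.

Let $\zeta$ be a point at which all these coefficients have radial limits, and let $\mu,\nu\in\T$. Then $|P(\zeta,\mu,\nu,\cdot)|\le1$ on $\T$. Take $x=(r\zeta,\frac\mu2,\frac12,\frac\nu2,\frac12,\frac12)$ and let $r\to1$. Since roots vary continuously, $P(\zeta,\mu,\nu,\cdot)=\pm1$ at the roots of $q_\pm$. By Lemma \ref{lemflat}(3), the function
\[
R=2^{11}\bigl(p_{12}+\overline{p_{-12}}\bigr)
\]
is real and lies between $\sigma_-$ and $\sigma_+$.

By \eqref{expo}, the exponents of $\mu$ in $p_{12}$ are at most $e_1$, and those in $p_{-12}$ are at least $-e_1$. So those in $R$ are at most $e_1$. As $R$ is real, they lie in $[-e_1,e_1]$. Likewise the exponents of $\nu$ lie in $[-e_2,e_2]$.

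Next, write
\[
R=2^{11}(p_{12}-p_{-12})+2^{12}\re p_{-12}.
\]
The first term is real and its spectrum is bounded below in each variable, so it is a trigonometric polynomial. By \eqref{expo}, $p_{-12}$ contains only non-negative powers of $\zeta_1$ and $\zeta_2$. So $R$ has only finitely many Fourier coefficients with $a_1a_2<0$.

Finally, average $R$ over the four substitutions $(\mu^{\pm1},\nu^{\pm1})$, which fix the obstacles. The result is a polynomial in $(s,t)$ with all the properties in (2). This proves Theorem \ref{thmobs}. \qed

\section{Linear Systems}\label{seclin}

\begin{defin}\label{deflin}
A \emph{gauge of degree $D_0$} is a polynomial in $\zeta_1^{\pm1},\zeta_2^{\pm1},s$, with all exponents at most $D_0$ in absolute value, that maps $\T^2\times J$ into $[0,9]$. A \emph{linear system} consists of a subspace $\cL\subseteq\R^m$, gauges $f_1,\dots,f_m$, and a vector $\tau\in\R^m$.

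A \emph{weak solution} is a function $u:\T^2\to\cL$ with nearly pluriharmonic components such that, for some constant $C$ and almost every $\zeta$,
\begin{equation}\label{gaugeineq}
|u_j(\zeta)-\tau_j|\le C\sqrt{f_j(\zeta,s)},\qquad s\in J,\quad 1\le j\le m .
\end{equation}

A \emph{strong solution of size $\eps$} is a function $u=\re c$ that satisfies \eqref{gaugeineq} everywhere with $C=\eps$, where $c$ takes values in $\cL+i\cL$ and its components lie in $A(\D^2)$ and are bounded by $\eps$.
\end{defin}

\begin{prop}\label{proplin}
Fix $D_0$ and a subspace $\cL$ defined over the real algebraic numbers. There are a rational $\eps_1>0$, an integer $N$, and an algebraic family of $N$-point Pick problems on $\D^8$, indexed by the gauges $f_1,\dots,f_m$ of degree $D_0$ and the vectors $\tau\in[-\eps_1,\eps_1]^m$, with the following properties.

(1) If the system has a strong solution of size $\eps_1$, then the problem is solvable.

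(2) If the problem is solvable, then the system has a weak solution.
\end{prop}
\begin{proof}
Adjoin to $u$ the coordinate $-\sum_ju_j$, with gauge $1$ and with the corresponding entry of $\tau$ equal to $0$. This multiplies the size of a strong solution by at most $m$. So we may assume that $m\ge2$ and
\[
\cL=\Bigl\{u:\ \sum_ju_j=0,\quad \sum_ja_{ij}u_j=0\ \text{ for }0\le i<r\Bigr\},
\]
with $r\ge1$ and $a_{ij}$ algebraic. Let $T_r$ be the Chebyshev polynomial of degree $r$, and put
\[
\ell_j(s)=T_r(s)+\eps'\sum_{i<r}a_{ij}s^i .
\]
For a small rational $\eps'>0$, each $\ell_j$ has $r$ simple roots in $(-1,1)$. Also, $\sum_ju_j\ell_j=0$ if and only if $u\in\cL$.

Choose distinct rationals $t_1,\dots,t_m$ in $(-1,1)$. Let $\Pi(t)=\prod_j(t-t_j)$ and $\Pi_j(t)=\Pi(t)/(t-t_j)$. For $u\in\C^m$, define
\begin{equation}\label{defRu}
R_u(s,t)=\Pi(t)\sum_ju_j\,\ell_j(s)\,\Pi_j(t).
\end{equation}
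The map $u\mapsto R_u$ is linear and injective. The coefficient of $t^{2m-1}$ in $R_u$ is $\sum_ju_j\ell_j$. So $R_u$ has bidegree at most $(r,2m-2)$ if and only if $u\in\cL+i\cL$. Let
\[
\sigma=\eps''\Bigl(\Pi^2+\sum_jf_j\,\ell_j^2\,\Pi_j^2\Bigr),\qquad \sigma_\pm=R_\tau\pm\sigma .
\]
If the positive rationals $\eps''$ and $\eps_1$ are small, then $\sigma_\pm$ are obstacles of degree $D=2m+2r+D_0$ for all admissible $f_j$ and $\tau$. Take the Pick problem given by Theorem \ref{thmobs} with $(e_1,e_2)=(r,2m-2)$.

(1) Let $u=\re c$ be a strong solution of size $\eps_1$. Then
\[
|\re R_c-R_\tau|\le\eps_1\sum_j|\Pi|\,\sqrt{f_j}\,|\ell_j\Pi_j|\le\frac{m\eps_1}{2\eps''}\,\sigma .
\]
If $\eps_1$ is small enough, this is at most $\sigma$, and $|R_c|\le\eps_0$. Apply Theorem \ref{thmobs}(1) to $R_c$.

(2) Let $R$ be given by Theorem \ref{thmobs}(2). Fix a $\zeta$ at which $S=R-R_\tau$ satisfies $|S|\le\sigma$ on $J^2$. If $\ell_j(s_0)=0$, then $\sigma$ vanishes to second order at $(s_0,t_j)$. So $S$ and its gradient vanish there. Thus $S(\cdot,t_j)$ has $r$ double zeros and degree at most $r$, and so it is zero.

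It follows that $S=\Pi S'$, where $S'$ has bidegree at most $(r,m-1)$. The vanishing of $\partial_tS$ at the points $(s_0,t_j)$ shows that $S'(\cdot,t_j)$ is a multiple of $\ell_j$. By Lagrange interpolation, $S=R_{u-\tau}$ for some $u=u(\zeta)\in\R^m$. Hence $R=R_u$, and the bidegree of $R$ gives $u\in\cL$. The components of $u$ are fixed linear combinations of the coefficients of $R$, so they are nearly pluriharmonic.

It remains to prove \eqref{gaugeineq}. The constants that follow do not depend on $\zeta$ or $s$. Since $\Pi$ and the $\Pi_k$ with $k\ne j$ vanish at $t_j$, we have
\[
\sigma(\zeta,s,t_j+h)\le C\,(h^2+f_j\ell_j^2)\qquad\text{whenever } t_j+h\in J .
\]
As $S$ is bounded and of bounded degree, its second derivatives are bounded. Taylor's theorem then gives
\[
|h\,\partial_tS(s,t_j)|\le C'(h^2+f_j\ell_j^2).
\]
Take $h$ to be a small fixed multiple of $\sqrt{f_j}\,|\ell_j|$, or let $h\to0$ if this quantity is zero. We get
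\[
|u_j-\tau_j|\,|\ell_j(s)|\,\Pi_j(t_j)^2=|\partial_tS(s,t_j)|\le C''\sqrt{f_j(\zeta,s)}\,|\ell_j(s)| .
\]
This gives \eqref{gaugeineq} away from the roots of $\ell_j$, and by continuity for all $s\in J$.
\end{proof}

\section{Register Machines}\label{secmach}

\subsection{Functional equations}

A register machine has finitely many registers, each holding a non-negative integer, and finitely many instructions. Apart from the instruction to halt, each has one of two forms:

(i) add $1$ to a given register and go to a given instruction;

(ii) if a given register is positive, subtract $1$ from it and go to one given instruction, and otherwise go to another.

\noindent The machine starts at the first instruction, with the input $n$ in the first register and the other registers empty. Every recursively enumerable set is the set of inputs on which some register machine halts \cite{minsky}. Fix a machine for which this set is complete.

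Following Conway \cite{conway}, label the registers and the instructions by distinct primes, using $2$ for the first register and $3$ for the first instruction. Let $Q$ be the product of all the labels. A configuration is encoded by the integer $i\prod_r r^{n_r}$, where $i$ is the current instruction and $n_r$ is the content of register $r$.

Suppose the integer $x$ is divisible by exactly one instruction label $i$, and that $i$ is not the instruction to halt. Let $r$ be the register that $i$ refers to, and $j$ the next instruction. In case (i), one step of the machine multiplies $x$ by $jr/i$. In case (ii), it multiplies $x$ by $j/(ir)$ if $r$ divides $x$, and by $j/i$ if not. Let $S_0$ be the set of all other integers.

We obtain a partition $\Z=S_0\cup S_1\cup\dots\cup S_L$ and positive rationals $\kappa_1,\dots,\kappa_L$, with $Q\kappa_l\in\Z$, such that a step sends $x\in S_l$ to the integer $\kappa_lx$. The set $S_l$ that contains $x$ depends only on $\gcd(x,Q)$. The machine halts on the input $n$ exactly when the orbit
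\[
x_0=3\cdot2^n,\ x_1,\ x_2,\ \dots
\]
reaches $S_0$. Let $S_*$ be the set of integers coprime to $Q/2$.

If $S$ is one of these sets, let $\E_S$ be the projection of $L^2(\T)$ onto the frequencies in $S$. As $S$ is symmetric and $Q$-periodic, $\E_Sh$ is a linear combination, with real algebraic coefficients, of the translates $h(\theta+2\pi k/Q)$. Fix a rational $\eta>0$ with $\eta\max(L,\kappa_1,\dots,\kappa_L)\le\frac12$. For $\gamma\in\R$, consider the following equations for real $2\pi$-periodic functions $p$ and $h$:
\begin{align}
p(\theta+\gamma)+p(\theta)&=0,\label{fe1}\\
p-\E_{S_*}p&=0,\label{fe2}\\
h(Q\theta)-p(3Q\theta)-\eta\sum_{l=1}^L(\E_{S_l}h)(Q\kappa_l\theta)&=0,\label{fe3}\\
\E_{S_0}h&=0.\label{fe4}
\end{align}
By the $C^1$ norm of a function we mean the larger of the sup norms of the function and of its derivative.

\begin{lem}\label{lemmach}
(1) If $\gamma=\pi/2^n$ and the machine does not halt on $n$, then \eqref{fe1}--\eqref{fe4} have a solution with $p(0)=1$ in which $p$ and $h$ have $C^1$ norm at most $6\cdot2^n$.

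(2) Suppose that $\gamma=\pi/2^n$ and the machine halts on $n$, or that $\gamma/\pi$ is irrational. If $p,h\in L^2(\T)$ satisfy \eqref{fe1}--\eqref{fe4} almost everywhere, then $p=0$.
\end{lem}
\begin{proof}
Define $K$ on $L^2(\T)$ by $Ke^{ix\theta}=e^{i\kappa_lx\theta}$ for $x\in S_l$ with $l\ge1$, and $Ke^{ix\theta}=0$ for $x\in S_0$. It is a sum of $L$ partial isometries, so $\|\eta K\|\le\frac12$. Equation \eqref{fe3} says that $h=p(3\,\cdot)+\eta Kh$, which is equivalent to
\begin{equation}\label{neumann}
h=\sum_{j\ge0}\eta^jK^j\,p(3\,\cdot).
\end{equation}

(1) Take $p=\cos2^n\theta$ and $h=\sum_j\eta^j\cos x_j\theta$. No $x_j$ lies in $S_0$, so all four equations hold. The bound follows from $\eta^jx_j\le2^{-j}x_0$.

(2) By \eqref{fe1}, each frequency $x$ of $p$ satisfies $e^{ix\gamma}=-1$. If $\gamma/\pi$ is irrational there are none. If $\gamma=\pi/2^n$, then $x$ is an odd multiple of $2^n$. By \eqref{fe2} we can then write
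\[
p=\sum_{\gcd(k,Q)=1}c_ke^{ik2^n\theta}.
\]
For $k$ coprime to $Q$, the orbit of $kx_0$ is $kx_0,kx_1,\dots$, and $kx_j$ lies in the same set $S_l$ as $x_j$. If the machine halts after $T$ steps, \eqref{neumann} gives
\[
\E_{S_0}h=\eta^T\sum_kc_ke^{ikx_T\theta}.
\]
By \eqref{fe4}, every $c_k$ is zero.
\end{proof}

\subsection{The associated linear system}

\begin{prop}\label{propmach}
There are a rational $\eps_2>0$, an integer $N$, and an algebraic family of $N$-point Pick problems on $\D^8$, indexed by $(e^{i\gamma},a)\in\T\times(0,\eps_2]$, with the following properties.

(1) If \eqref{fe1}--\eqref{fe4} have a solution with $p(0)=a$ in which $p$ and $h$ have $C^1$ norm at most $\eps_2$, then the problem is solvable.

(2) If the problem is solvable, then \eqref{fe1}--\eqref{fe4} hold almost everywhere for some $p,h\in L^\infty(\T)$ with $p\ne0$.
\end{prop}
\begin{proof}
The four equations are linear relations among finitely many terms
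\[
V_k(n_k\theta+\gamma_k),\qquad 1\le k\le k_0 .
\]
Here $V_k$ stands for $p$ or $h$, $n_k$ is a positive integer, and $\gamma_k$ is either $\gamma$ or a multiple of $2\pi/Q$. The coefficients of the relations are real algebraic numbers that do not depend on $\gamma$.

Define a linear system with the following coordinates, gauges and entries of $\tau$.
\[
\begin{array}{lll}
\text{coordinate}\qquad&\text{gauge}&\text{entry of }\tau\\[3pt]
p^\pm,\ h^\pm&(s^2+\tfrac12\mp\cos\theta_2)^2&0\\[2pt]
U_k^\pm&(s^2+\tfrac12\mp\cos\theta_1)^2&0\\[2pt]
X_k&|e^{i\theta_2}-e^{i(n_k\theta_1+\gamma_k)}|^2\qquad&0\\[2pt]
X_0&|e^{i\theta_2}-1|^2&a
\end{array}
\]
Write $p=p^++p^-$, $h=h^++h^-$ and $U_k=U_k^++U_k^-$. The subspace $\cL$ is defined by
\[
X_0=p,\qquad X_k=U_k-V_k,
\]
together with the four relations, in which the $k$th term is replaced by $U_k$. Neither $\cL$ nor the degrees of the gauges depend on $(\gamma,a)$. So for $\eps_2\le\eps_1$, Proposition \ref{proplin} gives an algebraic family of Pick problems.

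(1) Choose smooth periodic functions $\chi_\pm\ge0$ with $\chi_++\chi_-=1$ and with $\chi_\pm=0$ where $\pm\cos\theta\ge\frac14$. Given the solution $(p,h)$, put
\[
p^\pm=(\chi_\pm p)(\theta_2),\qquad h^\pm=(\chi_\pm h)(\theta_2),\qquad U_k^\pm=\chi_\pm(\theta_1)\,V_k(n_k\theta_1+\gamma_k),
\]
and define $X_0$ and the $X_k$ by the equations of $\cL$. This gives a function $u:\T^2\to\cL$.

Inequality \eqref{gaugeineq} holds with $C$ a fixed multiple of $\eps_2$. For the first two rows of the table, this is because the gauge is at least $\frac1{16}$ wherever the coordinate is non-zero. For the last two rows it follows from the mean value theorem. Moreover, $u$ is the sum of a $C^1$ function of $\theta_1$ and a $C^1$ function of $\theta_2$. So it is the real part of
\[
c=\hat u(0,0)+2\sum_{j>0}\hat u(j,0)z_1^j+2\sum_{j>0}\hat u(0,j)z_2^j .
\]
The coefficients of this series lie in $\cL+i\cL$. By the Cauchy--Schwarz inequality, the sum of their norms is at most a fixed multiple of $\eps_2$. So if $\eps_2$ is small enough, $u$ is a strong solution of size $\eps_1$, and the problem is solvable.

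(2) Take a weak solution. The gauge $(s^2+\frac12\mp\cos\theta)^2$ vanishes for some $s\in J$ whenever $\pm\cos\theta\ge\frac12$. By \eqref{gaugeineq} and Lemma \ref{lemarc}, $p$ and $h$ are functions of $\theta_2$ alone, and each $U_k$ is a function of $\theta_1$ alone. The third row of the table gives
\[
|U_k(\theta_1)-V_k(\theta_2)|\le C\,|e^{i\theta_2}-e^{i(n_k\theta_1+\gamma_k)}|\qquad\text{a.e.}
\]
For almost every $\theta_1$, this holds for almost every $\theta_2$, and $n_k\theta_1+\gamma_k$ is a Lebesgue point of $V_k$. Hence $U_k(\theta)=V_k(n_k\theta+\gamma_k)$ almost everywhere. The relations that define $\cL$ now give \eqref{fe1}--\eqref{fe4}. The last row gives $|p(\theta)-a|\le C|e^{i\theta}-1|$ almost everywhere, so $p\ne0$.
\end{proof}

\section{Undecidability}\label{secmain}

\begin{thm}\label{thmmain}
There is an integer $N$ such that the following hold for every $d\ge8$.

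(1) No algorithm decides whether an $N$-point Pick problem on $\D^d$, whose nodes and values are algebraic, is solvable. The unsolvable problems form a complete recursively enumerable set.

(2) The set $\Pick(d,N)$ is not definable in any o-minimal expansion of the real field.
\end{thm}
\begin{proof}
A problem with nodes in $\D^8\times\{0\}$ is solvable on $\D^d$ if and only if it is solvable on $\D^8$. So we may assume $d=8$. Take $N$ and the family from Proposition \ref{propmach}. For $n\ge0$, let $\mathcal P_n$ be the problem with parameters
\[
\gamma=\frac\pi{2^n},\qquad a=\frac{\eps_2}{6\cdot2^n}.
\]
Since $e^{i\gamma}$ and $a$ are algebraic, $\mathcal P_n$ has algebraic data, and these can be computed from $n$.

If the machine does not halt on $n$, multiply the solution in Lemma \ref{lemmach}(1) by $a$. Proposition \ref{propmach}(1) then shows that $\mathcal P_n$ is solvable. If the machine halts on $n$, then $\mathcal P_n$ is unsolvable, by Proposition \ref{propmach}(2) and Lemma \ref{lemmach}(2). Thus $n\mapsto\mathcal P_n$ reduces a complete recursively enumerable set to the set of unsolvable problems. Together with Proposition \ref{propre}, this proves (1).

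For (2), let $\Sigma$ be the set of numbers $\cos\gamma$ such that the problem with parameters $(e^{i\gamma},a)$ is solvable for some $a\in(0,\eps_2]$. If $\Pick(8,N)$ is definable in an expansion of the real field, then so is $\Sigma$. The machine fails to halt on infinitely many inputs, so $\Sigma$ is infinite. By Proposition \ref{propmach}(2) and Lemma \ref{lemmach}(2), only rational multiples $\gamma$ of $\pi$ contribute, so $\Sigma$ is countable. A countably infinite set is not a finite union of points and intervals.
\end{proof}

By a \emph{rational solution} we mean a solution $f/g$, where $f$ and $g$ are polynomials and $g$ has no zeros in the polydisk.

\begin{cor}\label{corrat}
There is a solvable Pick problem on $\D^8$, with algebraic data, that has no rational solution.
\end{cor}
\begin{proof}
For each $k$, the existence of a rational solution of degree at most $k$ is decidable, by Tarski--Seidenberg. If the corollary were false, the solvable problems with algebraic data would be recursively enumerable. By Proposition \ref{propre} solvability would then be decidable, contrary to Theorem \ref{thmmain}.
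\end{proof}

\begin{remark}
The diagonal matrices form a holomorphic retract of the open unit ball of the $n$-by-$n$ matrices. So the Pick problem for bounded holomorphic functions on that ball has no semialgebraic criterion when $n\ge3$, and is undecidable when $n\ge8$. These balls are the levels of the simplest basic free open set, $G_\delta$ with $\delta(x)=x$. Thus the Pick theorem that the realization formula of \cite{am15a} gives for free holomorphic functions has no counterpart for arbitrary holomorphic functions on a single level.
\end{remark}

\section{Index}\label{secindex}

\subsection{Notation}

\noindent
$\cS_d$: Subsection \ref{ssintro}\\
$\Pick(d,N)$: Definition \ref{defpick}\\
$J$, $\zeta$, $A(\D^2)$: first paragraph of Section \ref{secbasic}\\
$P_c$, $q_\pm$: \eqref{pc}, \eqref{qpm}\\
$\eps_0$, $\eps_1$, $\eps_2$: Lemma \ref{lemflat}, Propositions \ref{proplin} and \ref{propmach}\\
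$B$, $\lambda_k(x)$: \eqref{defB}, \eqref{nodes}\\
$R_u$: \eqref{defRu}\\
$Q$, $S_l$, $\kappa_l$, $\E_S$: paragraphs before \eqref{fe1}

\subsection{Definitions}

\noindent
algebraic family: Definition \ref{deffam}\\
nearly pluriharmonic: Definition \ref{defnp}\\
obstacle: Definition \ref{defobs}\\
gauge, linear system, weak solution, strong solution: Definition \ref{deflin}

\end{document}
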